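\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}

\title{The Zilber--Pink conjecture for curves in $Y(1)^3\times G$}
\author{Claude}
\date{Autonomous unpublished manuscript}
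\subjclass{11G18, 14G35, 11G50}
\allowdisplaybreaks

\begin{document}

\begin{abstract}
Let $G$ be a semiabelian variety over $\Qb$. We prove the Zilber--Pink conjecture for all curves in $Y(1)^3\times G$ defined over $\Qb$. More generally, for every $n$, we show that the conjecture for a curve in $Y(1)^n\times G$ follows from the conjecture for its projection to $Y(1)^n$. No assumption is made on the degrees of the coordinates, on the points at infinity, or on the cosets of $G$ which contain the projection of the curve.
\end{abstract}

\maketitle

\section{Introduction}

Regard the points of $Y(1)$ as $j$-invariants, and write $x\sim y$ if the elliptic curves with $j$-invariants $x,y$ are isogenous. Let $G$ be a semiabelian variety over $\Qb$, for example $\Gm^r$ or an abelian variety. A special subvariety of $Y(1)^n\times G$ is a product $V\times W$, where $W$ is a component of an algebraic subgroup of $G$, and $V$ is a component of a variety defined by modular equations $\Phi_N(x_i,x_j)=0$ and by setting some coordinates equal to singular moduli. Call an irreducible curve \emph{generic} if it lies in no proper special subvariety. We prove the following case of the Zilber--Pink conjecture.

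\begin{theorem}\label{thm:main}
Let $n\leq 3$ and let $C\subset Y(1)^n\times G$ be a generic curve over $\Qb$. Then only finitely many points of $C$ lie on a special subvariety of codimension at least $2$.
\end{theorem}

The conjecture is known for curves in each of the two factors. For $Y(1)^2$ it is Andr\'e's theorem \cite{Andre98}. For $Y(1)^3$ it was recently proved by Papas \cite[Th.~1.1]{Papas26}, after partial results of Habegger and Pila \cite{HP12}, Daw and Orr \cite{DawOrr}, and others. For $G$ it is due to Barroero, K\"uhne, and Schmidt \cite{BKS23}, following Maurin \cite{Maurin08} for tori and Habegger and Pila \cite{HP16} for abelian varieties. Our contribution is to handle the points which satisfy one relation in each factor, and we do this for all $n$.

\begin{theorem}\label{thm:mixed}
Let $n\geq 1$ and let $C\subset Y(1)^n\times G$ be a generic curve over $\Qb$. There are only finitely many $(x,P)\in C$ such that $x$ lies in a proper special subvariety of $Y(1)^n$ and $P$ lies in a proper algebraic subgroup of $G$.
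\end{theorem}

The conclusion of Theorem~\ref{thm:main} thus holds, for any $n$, as soon as it holds for the projection of $C$ to $Y(1)^n$.

Fowler and Tron \cite{FowlerTron} showed that, for $\alpha\neq0$, the equation $x-y=\alpha$ has at most one solution in singular moduli. Theorem~\ref{thm:mixed} gives information about its solutions in isogenous pairs.

\begin{corollary}\label{cor:ML}
\leavevmode
\begin{enumerate}
\item Let $\alpha\in\Qb^\times$ and let $\Gamma\subset\Qb^\times$ be a subgroup of finite rank. For all but finitely many pairs $x\sim y$ with $x-y=\alpha$, the numbers $x,y$ are multiplicatively independent modulo $\Gamma$.
\item Let $B/\Qb$ be an elliptic curve and let $\Gamma\subset B(\Qb)$ be a subgroup of finite rank. Let $f_1,f_2\in\Qb(B)$ be non-constant, with $\Phi_N(f_1,f_2)\neq0$ for all $N$. Then $f_1(P)\sim f_2(P)$ for only finitely many $P\in\Gamma$.
\end{enumerate}
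\end{corollary}

Earlier results which combine modular relations with relations in a constant group include the following:
\begin{itemize}
\item Pila \cite{Pila11} described the special points on subvarieties of products of modular curves, elliptic curves, and tori.
\item Buium and Poonen \cite{BuiumPoonen09} treated CM points, and Baldi \cite{Baldi20} a fixed isogeny class, against a subgroup of finite rank of an elliptic curve.
\item Pila and Tsimerman \cite{PT17} and Aslanyan, Eterovi\'c, and Fowler \cite{AEF} studied the conjecture in $Y(1)^n\times\Gm^r$ in connection with multiplicative relations among singular moduli and their differences.
\end{itemize}

The difficulty in Theorem~\ref{thm:mixed} is to bound the height of the points concerned in terms of their degree. Such a bound is immediate if a non-constant coordinate of $x$ is a singular modulus or lies in a fixed isogeny class. It also follows from \cite{BMZ99,Viada03} if the projection of $C$ to $G$ lies in no translate of a proper algebraic subgroup. In these situations the theorem follows by standard methods. Translates, however, are what give the conjecture its Mordell--Lang content, as in Corollary~\ref{cor:ML}. Inside a translate, one relation in $G$ does not bound the height, as $x=2^k$ shows. The bound of \cite{HP12} for one relation $x_1\sim x_2$ requires that $x_1,x_2$ have different degrees on $C$. We will therefore have to use the two relations together.

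\subsection{Overview of proof}

Section~\ref{sec:background} collects the results that we quote. In Section~\ref{sec:begin}, we reduce to relations in a group $B$ of dimension one, and state the key bound $h\ll d$ for the height $h$ of a point $s$ of degree $d$ (Proposition~\ref{prop:height}). Its proof depends on the nature of $B$.

In Section~\ref{sec:elliptic}, the group $B$ is an elliptic curve. By considering a curve halfway along the isogeny, we show that almost all of the height of $x_1(s)$ comes from a fixed finite set of places. Some conjugate of $s$ is then extremely close to a pole of $x_1$. Linear forms in elliptic logarithms rule this out, much as in Lang's approach to integral points \cite{Lang64}.

This fails for $B=\Gm$, which is treated in Section~\ref{sec:torus}. Here the multiplicative relation forces a positive proportion of the conjugates of $s$ to cluster at a single place. The isogeny lifts $s$, without increasing its degree, to a cover of $C$ of degree about $\ell^3/2$, where $\ell$ is a fixed large prime. We show that the cluster occupies at most $10\ell^2$ sheets of this cover. The lifted conjugates are then closer together than Mumford's formula \cite{Mumford65} allows, unless $d$ is bounded. Points of bounded degree are handled by a theorem of Cadoret and Tamagawa \cite{CT13}.

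In Section~\ref{sec:count}, we conclude by the strategy of Pila and Zannier \cite{PZ08}.

\subsection{Limits of the method}

We do not prove Theorem~\ref{thm:main} for $n\geq4$. What is missing there is purely modular, namely the finiteness of the points with $x_1\sim x_2$ and $x_3\sim x_4$. Our proof is ineffective, since \cite{CT13} rests on theorems of Faltings. The preprint \cite{Papas26} is used only in deducing the case $n=3$ of Theorem~\ref{thm:main} from Theorem~\ref{thm:mixed}.

\section{Background}\label{sec:background}

Let $K$ be a number field. For each place $w$ of $K$, let $\CC_w$ be the completion of an algebraic closure of $K_w$, and fix a $K$-embedding $\Qb\subset\CC_w$. The absolute value $|\cdot|_w$ extends a standard one on $\Q$, and $n_w=[K_w:\Q_w]/[K:\Q]$. The absolute logarithmic height of $x\in\Qb$ is $h(x)$, and $|a|$ is the maximum norm of $a\in\Z^r$.

\subsection{Isogenies}

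An isogeny of least degree between two elliptic curves is cyclic.

\begin{lemma}\label{lem:isog}
Let $x,y\in\Qb$ with $x\sim y$, and let $D=[\Q(x,y):\Q]$.
\begin{enumerate}
\item The least degree of an isogeny between the corresponding curves is $\ll D^3(1+h(y))^2$, with an absolute implied constant.
\item If there is such an isogeny of degree $N$, then $|h(x)-h(y)|\leq10+12\log N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is a weak form of \cite[Th.~1.4]{GR14}, as the Faltings height is $\ll 1+h(y)$. Part (2) follows from \cite[Th.~1.1]{Pazuki19}.
\end{proof}

\subsection{Linear relations}

Let $B$ be $\Gm$ or an elliptic curve over $K$. We write $B$ additively, except in Section~\ref{sec:torus}. Fix a Weil height $h\geq0$ on $B$.

\begin{lemma}\label{lem:masser}
For each $r$ there is $\kappa=\kappa(B,r)$ with the following property. If $P_1,\ldots,P_r\in B(\Qb)$ are linearly dependent over $\Z$, have heights at most $H\geq1$, and are defined over an extension of $K$ of degree $d$, then $\sum a_iP_i=0$ for some non-zero $a\in\Z^r$ with $|a|\ll(dH)^\kappa$.
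\end{lemma}

\begin{proof}
Masser \cite{Masser88} bounds $|a|$ polynomially in $H$, the number of torsion points over the field, and the reciprocal of the least positive canonical height over the field. The last two are polynomially bounded in $d$, by \cite{Dobrowolski79} for $\Gm$ and \cite{Masser89} for elliptic curves.
\end{proof}

\begin{lemma}\label{lem:logs}
Let $B$ be an elliptic curve, let $P_1,\ldots,P_r\in B(K)$, and let $w$ be a place of $K$. There is $\kappa$ such that, if $a\in\Z^r$ and $z\in\CC_w$ satisfy
\[|z|_w\leq\exp\left(-\kappa(\log(3+|a|))^\kappa\right)\quad\text{and}\quad\exp_B(z)=\sum a_iP_i,\]
then $z=0$.
\end{lemma}

\begin{proof}
This is the usual lower bound for linear forms in fixed elliptic logarithms. If $w$ is archimedean, then $z$ is a combination of periods and fixed logarithms with integer coefficients $\ll1+|a|$, and we apply \cite[Th.~2.1]{David95}.

Let $w$ be finite. Fix $m\geq1$ such that the $mP_i$ are $\End(B)$-linear combinations of points $\exp_B(u_j)$ which are algebraic and independent over $\End(B)$, with the $u_j$ small. Then $mz=\sum b_ju_j$, where $b_j\in\End(B)$ has size $\ll|a|$. If $z\neq0$, then the hyperplane $\sum b_jX_j=0$ is the Lie algebra of an algebraic subgroup, and it has height $\ll\log(3+|a|)$. The ultrametric case of Gaudron's main theorem \cite[\S1]{Gaudron07} bounds the logarithm of its distance from $(u_j)$ from below by a polynomial in this height.
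\end{proof}

\subsection{Heights on curves}\label{subsec:heights}

Let $X/K$ be a smooth, projective, geometrically irreducible curve, and let $h\geq1$ be a height attached to a divisor of degree $1$. For $b\in X(K)$, choose local heights $\lambda_{b,w}\geq0$ on $X(\CC_w)\setminus\{b\}$. If $s\neq b$ has conjugates $s_1,\ldots,s_d$ over $K$, put
\[h_b(s)=\frac1d\sum_wn_w\sum_{i=1}^d\lambda_{b,w}(s_i).\]
We use the following standard facts, see \cite[Chapters~2 \& 9]{BG06}.
\begin{enumerate}
\item[(H1)] The height attached to a divisor $D$ is $(\deg D+o(1))h(s)$ as $h(s)\to\infty$. In particular, $h_b(s)=(1+o(1))h(s)$.
\item[(H2)] If the zeros and poles of $f\in K(X)^\times$ are $K$-rational, then $\log|f|_w=-\sum_b\ord_b(f)\lambda_{b,w}+O(1)$. If $b\neq b'$, then $\min\{\lambda_{b,w},\lambda_{b',w}\}=O(1)$. Both error terms vanish for all but finitely many $w$.
\item[(H3)] Let $t$ be a uniformiser at $b$. If $\lambda_{b,w}(s)$ is large, then $s$ lies in a small $w$-adic disc around $b$ and $\lambda_{b,w}(s)=-\log|t(s)|_w+O(1)$.
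\end{enumerate}
Choose also local heights $\delta_w\geq0$ for the diagonal of $X\times X$. If $P\neq Q$ lie in a small disc with coordinate $t$, then $\delta_w(P,Q)=-\log|t(P)-t(Q)|_w+O(1)$.

\begin{lemma}\label{lem:mumford}
Suppose that $X$ has genus $g\geq2$. Let $s\in X(\Qb)$ have conjugates $s_1,\ldots,s_d$ over $K$, and let $w$ be a place of $K$. Then, as $h(s)\to\infty$,
\[\sum_{i\neq j}\delta_w(s_i,s_j)\leq[K:\Q]\left(2+\frac{2g}{d}+o(1)\right)d^2h(s).\]
\end{lemma}

\begin{proof}
Send $P\in X(\Qb)$ to the class of $P-K_X/(2g-2)$ in $\mathrm{Jac}(X)(\Qb)\otimes\R$. For a suitable normalisation of the N\'eron--Tate pairing, Mumford's formula (\cite{Mumford65}, \cite[\S9.4]{BG06}) states that the height attached to the diagonal is
\[h_\Delta(P,Q)=\frac{\|P\|^2+\|Q\|^2}{g}-2\langle P,Q\rangle+O(1).\]
Fixing $Q$, we see from (H1) that $\|P\|^2=(g+o(1))h(P)$. The $s_i$ all have the same norm, so $\|\sum s_i\|^2\geq0$ gives $-\sum_{i\neq j}\langle s_i,s_j\rangle\leq d\|s\|^2$. Hence
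\[\sum_{i\neq j}h_\Delta(s_i,s_j)\leq\left(2+2g/d+o(1)\right)d^2h(s).\]
The set of pairs $(s_i,s_j)$ is Galois stable. So the left hand side is, up to $O(d^2)$, equal to $\sum_vn_v\sum_{i\neq j}\delta_v(s_i,s_j)$. Discard the terms with $v\neq w$.
\end{proof}

The point of Lemma~\ref{lem:mumford} is that the constant $2$ does not depend on $X$.

\section{Beginning the proof of Theorem~\ref{thm:mixed}}\label{sec:begin}

\subsection{Reduction to a group of dimension one}\label{subsec:setup}

If either projection of $C$ is constant, then genericity shows that there are no points as in Theorem~\ref{thm:mixed}. So assume that both projections have finite fibres. By \cite[Th.~1.1]{BKS23}, a curve over $\Qb$ in $G$ which lies in no proper algebraic subgroup meets the union of the algebraic subgroups of codimension $\geq2$ in a finite set. We need thus consider only points $P$ in a subgroup $H$ of codimension $1$.

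The quotient $G/H$ is then $\Gm$ or an elliptic quotient of the abelian part of $G$. So there is a finite list of one-dimensional groups $B$ such that each such $P$ is killed by a non-zero element of some $\Hom(G,B)$. Fix $B$, and let $\gamma_1,\ldots,\gamma_r\colon C\to B$ be induced by a $\Z$-basis of $\Hom(G,B)$. Put $\gamma_a=\sum a_i\gamma_i$ for $a\in\Z^r$. Since $C$ is generic, $\gamma_a\neq0$ for $a\neq0$. Consequently,
\begin{equation}\label{eq:nonconst}
\text{if $a\neq0$ and $\gamma_a$ vanishes at some point, then $\gamma_a$ is non-constant.}
\end{equation}

A point of a proper special subvariety of $Y(1)^n$ has a coordinate which is a singular modulus, or two coordinates which are isogenous. By genericity, at least one of the coordinates involved is non-constant on $C$; call it $x_1$. It is therefore enough to prove the finiteness of the set $\U$ of $s\in C(\Qb)$ such that $\gamma_a(s)=0$ for some $a\neq0$, and such that a given one of the following holds:
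\begin{enumerate}
\item[(a)] $x_1(s)$ is a singular modulus;
\item[(b)] $x_1(s)\sim x_2$, where $x_2$ is constant;
\item[(c)] $x_1(s)\sim x_2(s)$, where $x_2$ is non-constant and $\Phi_N(x_1,x_2)\neq0$ for all $N$.
\end{enumerate}
In case (a), we put $x_2=1728$ for convenience. In case (c), we discard the points at which $x_1(s),x_2(s)$ are singular moduli; these are finite in number by \cite{Andre98}.

We may replace $C$ by a finite cover and remove finitely many points. So assume that $C$ is an affine open subset of a smooth projective curve $X$ of genus at least $2$, and that $x_i$ is the $j$-invariant of an elliptic scheme $\E_i\to C$ with a full level $3$ structure. Then $\E_i$ has multiplicative reduction at the poles of $x_i$ and good reduction at the other points of $X$. Let $K$ be a number field over which all these data, and all points of $X\setminus C$, are defined. Write $d(s)=[K(s):K]$. Implied constants may depend on these data, but never on $s$.

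\subsection{Monodromy}

Let $e=1$ in cases (a) and (b), and $e=2$ in case (c). On the universal cover of $C(\CC)$, let $\tau_i$ be a period ratio of $\E_i$ and let $L_i$ be a logarithm of $\gamma_i$. The $dL_i$ are differentials on $X$ with at most simple poles. Choose $L_{i_1},\ldots,L_{i_m}$ whose differentials form a basis of the $\CC$-span of the $dL_i$.

\begin{lemma}\label{lem:monodromy}
\leavevmode
\begin{enumerate}
\item The monodromy group of $\E_1,\ldots,\E_e$ is Zariski dense in $\SL_2^e$, and it maps onto $\SL_2(\F_\ell)^e$ for all large primes $\ell$.
\item The functions $\tau_1,\ldots,\tau_e,L_{i_1},\ldots,L_{i_m}$ are algebraically independent over $\CC$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Each projection has finite index in $\SL_2(\Z)$. If $e=2$ and the group is not dense, then Goursat's lemma shows that the two rational local systems become isomorphic on a finite cover of $C$. The space of homomorphisms between them is then a line. By the theorem of the fixed part \cite[\S4.1]{Deligne71}, it is a Hodge structure of weight $0$, hence of type $(0,0)$. So $\E_1,\E_2$ are isogenous on this cover, contrary to (c). The second assertion follows by strong approximation \cite{Nori87}.

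(2) The fundamental group acts on these functions through $\SL_2(\CC)^e\times\CC^m$. Let $M$ be the Zariski closure of its image. A non-zero differential with at most simple poles has a non-zero period on $C$, so $M$ maps onto $\CC^m$. By (1), the derived group of $M$ is $\SL_2(\CC)^e\times\{0\}$. So $M$ is the whole group, and acts transitively on $\mathbb{P}^1(\CC)^e\times\CC^m$. It also preserves the Zariski closure of the image of our functions.
\end{proof}

\subsection{The height bound}\label{subsec:height}

\begin{proposition}\label{prop:height}
In case (c), every $s\in\U$ satisfies $h(s)\ll d(s)$.
\end{proposition}

The proof occupies Sections~\ref{sec:elliptic} and \ref{sec:torus}. Suppose, for a contradiction, that $s$ runs through a sequence in $\U$ with $h(s)/d(s)\to\infty$. Write $h=h(s)$ and $d=d(s)$. Throughout these two sections, assertions are made for all sufficiently late terms of the sequence. In particular, $d\leq h$ and $h\to\infty$.

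Let $\phi\colon\E_{1,s}\to\E_{2,s}$ be an isogeny of least degree $N$. Since there is no complex multiplication, $\phi$ is unique up to sign. Each value of $N$ occurs for only finitely many $s$, so $N\to\infty$. By Lemmata~\ref{lem:isog} and \ref{lem:masser}, we may choose $a\neq0$ with $\gamma_a(s)=0$ and
\begin{equation}\label{eq:poly}
N+|a|\leq h^{O(1)}.
\end{equation}

\section{The case where \texorpdfstring{$B$}{B} is an elliptic curve}\label{sec:elliptic}

\subsection{Isogenous points are almost integral}

Let $F\in K[X_1,X_2]$ be a non-zero polynomial, of degree $D$ say, with $F(x_1,x_2)=0$. Let $S$ be a finite set of places of $K$ which contains the archimedean ones, and outside which the non-zero coefficients of $F$ are units.

\begin{lemma}\label{lem:integral}
The places not lying over $S$ contribute $O(N^{-1/2}(h+\log N))$ to $h(x_1(s))$.
\end{lemma}

\begin{proof}
For $k\mid N$, let $y_k$ be the $j$-invariant of the quotient of $\E_{1,s}$ by the unique subgroup of order $k$ of $\ker\phi$. Work in a number field containing $K(s)$ and the $y_k$. Let $v$ be a place of it, not over $S$, with $|x_1(s)|_v>1$, and put $\mu_i=\log|x_i(s)|_v$.

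Over $\CC_v$, the curve $\E_{1,s}$ is a Tate curve $\CC_v^\times/q^\Z$ with $-\log|q|_v=\mu_1$. Let $k$ be the order of the group of roots of unity in $\ker\phi$. Dividing by this group gives the Tate curve with parameter $q^k$. The image of $\ker\phi$ there has order $N/k$ and contains no non-trivial root of unity. Hence
\[\log|y_k|_v=k\mu_1\quad\text{and}\quad\mu_2=\frac{k^2}{N}\mu_1>0.\]
As $F$ vanishes at $(x_1(s),x_2(s))$, two distinct monomials of $F$ have the same absolute value there. So $\mu_2/\mu_1=i/j$ for some $1\leq i,j\leq D$. Thus, as $v$ varies, $k$ takes at most $D^2$ values, all of which are at least $(N/D)^{1/2}$. The places with a given value of $k$ contribute at most $h(y_k)/k$ to $h(x_1(s))$. Finally, $h(y_k)\ll h+\log N$ by Lemma~\ref{lem:isog}.
\end{proof}

\subsection{Approaching a pole}

We have $h(x_1(s))\gg h$ and $N\to\infty$. So Lemma~\ref{lem:integral} shows that, after replacing $s$ by a conjugate, $\log|x_1(s)|_w\gg h$ for some $w\in S$. By (H2) and (H3), $s$ then lies in a small disc around a pole $b$ of $x_1$, and
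\begin{equation}\label{eq:close}
0<|t(s)|_w\leq e^{-ch},
\end{equation}
where $t\in K(X)$ is a uniformiser at $b$ and $c>0$ is constant. Pass to a subsequence on which $w$ and $b$ are fixed.

Since $B$ is complete, the $\gamma_i$ extend to $X$. Near $b$ we have $\gamma_i=\gamma_i(b)+\exp_B(f_i(t))$, where $f_i\in tK[[t]]$ converges on a fixed disc. Put $f_a=\sum a_if_i$ and $z=f_a(t(s))$. The relation $\gamma_a(s)=0$ reads
\[\exp_B(z)=-\sum a_i\gamma_i(b).\]
By \eqref{eq:poly} and \eqref{eq:close}, $|z|_w\leq e^{-ch/2}$, while $\log(3+|a|)\ll\log h$. Lemma~\ref{lem:logs} therefore gives $z=0$.

By \eqref{eq:nonconst}, $df_a$ is the expansion of a non-zero regular differential on $X$. So the order $k$ of $f_a$ at $0$ is bounded in terms of the genus. The coefficient of $t^k$ in $f_a$ is a non-zero combination, with coefficients $a_i$, of elements of a fixed finite subset of $K$. By the product formula, its absolute value at $w$ is at least $h^{-O(1)}$. The later terms of $f_a(t(s))$ sum to $O(|a|\,|t(s)|_w^{k+1})$. So $z=0$ implies that $|t(s)|_w\geq h^{-O(1)}$, contradicting \eqref{eq:close}. This proves Proposition~\ref{prop:height} when $B$ is an elliptic curve.

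\section{The case where \texorpdfstring{$B=\Gm$}{B = Gm}}\label{sec:torus}

\subsection{The degree tends to infinity}

Consider an $\ell$-adic representation of $\pi_1(C)$ for which the Lie algebra of the image of the geometric fundamental group is perfect. Cadoret and Tamagawa \cite[Th.~1.1]{CT13} proved that, for all but finitely many points of $C$ of any given degree, the image of the Galois group of the point is open in the image of $\pi_1(C)$.

This applies to the Tate module of $\E_1\times\E_2$, whose geometric Lie algebra is $\mathfrak{sl}_2^2$ by Lemma~\ref{lem:monodromy}. At a point with isogenous fibres, the Galois image has dimension at most $4$, and so is not open. Hence $d\to\infty$ along our sequence.

\subsection{The conjugates cluster}

Fix a uniformiser $t_b$ at each $b\in X\setminus C$.

\begin{lemma}\label{lem:cluster}
There is a constant $\eta>0$ such that, after passing to a subsequence, the following holds for a fixed place $w$ of $K$ and a fixed $b\in X\setminus C$. The function $\gamma_a$ has a pole at $b$, and at least $\eta d$ of the conjugates $s_i$ of $s$ over $K$ lie in a small $w$-adic disc around $b$ and satisfy $|t_b(s_i)|_w\leq e^{-\eta h}$.
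\end{lemma}

\begin{proof}
The homomorphism $a\mapsto\operatorname{div}\gamma_a$ has torsion-free image. So, after a fixed change of basis of $\Z^r$, the divisors of $\gamma_1,\ldots,\gamma_k$ are linearly independent and the remaining $\gamma_i$ are constants in $K^\times$. Put $f=\prod_{i\leq k}\gamma_i^{a_i}$ and $A=\max_{i\leq k}|a_i|$. Then $A\geq1$ by \eqref{eq:nonconst}. Let $S$ be a finite set of places outside which the constant $\gamma_i$ are units and the error terms in (H2) vanish, for the $\gamma_i$ and the points of $X\setminus C$. There is an $S$-unit $Q\in K$ with
\[f(s_i)=Q\quad\text{for every conjugate $s_i$ of $s$}.\]
We have $|\ord_bf|\ll A$ for all $b$, and
\begin{equation}\label{eq:logf}
\log|f|_v=-\sum_b\ord_b(f)\lambda_{b,v}+O(A),
\end{equation}
with no error term if $v\notin S$. By the independence of the divisors, $f$ has a pole $b_0$ of order $\gg A$.

Suppose that $v\notin S$ and $\lambda_{b_0,v}(s_i)>0$. Then the other $\lambda_{b,v}(s_i)$ vanish, so $|Q|_v>1$, which is false. Thus only places in $S$ contribute to $h_{b_0}(s)$. By (H1), $\lambda_{b_0,w}(s_i)\gg h$ for some $w\in S$ and some $i$. Now (H2) and \eqref{eq:logf} give $\log|Q|_w\gg Ah$. Applying \eqref{eq:logf} again, we see that \emph{every} conjugate $s_i$ satisfies $\lambda_{b,w}(s_i)\gg h$ for some pole $b$ of $f$. The lemma follows from (H3) and the pigeonhole principle.
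\end{proof}

Call the conjugates given by Lemma~\ref{lem:cluster} \emph{clustered}, and write $t=t_b$.

\subsection{Lifting to a cover}

Fix an odd prime $\ell$, not lying below $w$, which is large enough for Lemma~\ref{lem:monodromy} and satisfies
\begin{equation}\label{eq:ell}
\ell>1+40[K:\Q]\eta^{-3}.
\end{equation}
Implied constants may now depend on $\ell$ also. Pass to a subsequence on which the class $\nu$ of $N$ modulo $\ell$ is constant.

Let $C'\to C$ be the finite \'etale cover, defined over $K$, whose points over $p\in C$ are the pairs $\pm\psi$ of non-zero homomorphisms $\psi\colon\E_{1,p}[\ell]\to\E_{2,p}[\ell]$ which raise the Weil pairing to the power $\nu$. Let $\mathcal{M}$ be the set of non-zero $2\times2$ matrices over $\F_\ell$ of determinant $\nu$. Whether or not $\nu=0$, the group $\SL_2(\F_\ell)^2$ acts transitively on $\mathcal{M}$, and $|\mathcal{M}|\geq\ell^3-\ell$. So the smooth completion $X'$ of $C'$ is geometrically irreducible, and
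\begin{equation}\label{eq:degree}
\deg(X'/X)\geq(\ell^3-\ell)/2.
\end{equation}
The isogeny $\phi$ is cyclic and unique up to sign, so it defines a point $s'\in C'(K(s))$ over $s$. The conjugates of $s'$ over $K$ are thus points $s_1',\ldots,s_d'$, where $s_i'$ lies over $s_i$ and is defined by a conjugate $\phi_i$ of $\phi$.

Put $t=u^\ell$. The local monodromy of $\E_1,\E_2$ at $b$ is unipotent. So their $\ell$-torsion points are given by Laurent series in $u$, which converge on a small punctured $w$-adic disc. Choose bases of the two groups of $\ell$-torsion points with the same Weil pairing. Let $\Omega\subset\mathcal{M}$ be the set of the matrices of the $\pm\phi_i$ in these bases, where $s_i$ runs over the clustered conjugates and $u$ over all the $\ell$-th roots of $t(s_i)$. The size of $\Omega$ does not depend on the choice of bases.

\subsection{The cluster occupies few sheets}

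\begin{lemma}\label{lem:sheets}
We have $|\Omega|\leq10\ell^2$.
\end{lemma}

If $w$ is finite, then the condition $|x_i|_w>1$ holds everywhere or nowhere on a small punctured disc around $b$. Since $x_1\sim x_2$ at the clustered conjugates, the same alternative holds for $i=1$ and $i=2$. So there are three cases to consider.

\subsubsection{The place $w$ is finite and $|x_1|_w,|x_2|_w>1$ near $b$}

The fibres of $\E_i$ near $b$ are Tate curves over $\CC_w$. Among the $\ell+1$ subgroups of order $\ell$ of a Tate curve, the group of roots of unity is the unique one whose quotient has the $j$-invariant of largest absolute value. These $\ell+1$ invariants are Laurent series in $u$, and for small $|u|_w$ each has the absolute value of its leading term. So, in our bases, the group of roots of unity is a line which does not depend on $u$ when $|u|_w$ is small.

An isogeny of Tate curves sends roots of unity to roots of unity. In suitable bases, therefore, all elements of $\Omega$ are upper triangular. There are at most $2\ell^2$ such matrices of determinant $\nu$.

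\subsubsection{The place $w$ is finite and $|x_1|_w,|x_2|_w\leq1$ near $b$}

We use the principle, familiar from \cite{GrossZagier85,Kaneko89}, that endomorphisms of small degree modulo a large ideal must commute.

The $\E_i$ extend over $b$. Choose Weierstrass equations for them near $b$, over a finite extension of $K_w$, whose fibres at $b$ are integral with unit discriminant. Let $\mathcal{O}$ be the ring of integers of a finite extension of $K_w$ over which these equations and all the $s_i$ and $\phi_i$ are defined. Let $I=\{z\in\mathcal{O}:|z|_w\leq e^{-\eta h/2}\}$. The equations at the clustered conjugates are integral and congruent modulo $I$ to those at $b$. So the corresponding $\phi_i$ reduce to homomorphisms $\overline{\phi}_i\colon A_1\to A_2$ between one and the same pair of elliptic curves over $\mathcal{O}/I$.

Say $s_1$ is clustered, and let $\alpha_i\in\End(A_1)$ be the composite of $\overline{\phi}_i$ with the dual of $\overline{\phi}_1$. By rigidity, $\End(A_1)$ embeds in the endomorphism ring of the special fibre. The commutator $\beta=\alpha_i\alpha_j-\alpha_j\alpha_i$ has trace $0$, so $\beta^2=-\deg\beta$. Also $\deg\beta\leq4N^4$, because $\deg\alpha_i=N^2$. Now $\beta$ acts as zero on the Lie algebra of $A_1$, which is free of rank one over $\mathcal{O}/I$. Hence $\deg\beta\in I$. A positive integer in $I$ is at least $e^{\eta h/2}$, so \eqref{eq:poly} forces $\beta=0$.

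The $\alpha_i$ thus generate a commutative ring, which has rank at most $2$. So the $\overline{\phi}_i$ generate a group of rank at most $2$, and induce at most $\ell^2$ distinct maps on the $\ell$-torsion of the special fibres, signs included. Reduction is injective on $\ell$-torsion since $w\nmid\ell$, and the reductions of our bases do not depend on $u$ when $|u|_w$ is small. Hence $|\Omega|\leq\ell^2$.

\subsubsection{The place $w$ is archimedean}

Here we use the determinant method of Bombieri and Pila \cite{BP89}. Write $u=\exp(2\pi\sqrt{-1}\,z/\ell)$. Near $b$, the fibre of $\E_k$ is $\CC/(\Z\tau_k+\Z)$ with
\[\tau_k=e_kz+\theta_k+O(|t|)\qquad(k=1,2),\]
where $e_k\geq0$ is the order of the pole of $x_k$ at $b$, the $\theta_k$ are constants, and $\im\theta_k>0$ if $e_k=0$. Use the bases $(\tau_k/\ell,1/\ell)$. To obtain all of $\Omega$, we take for each clustered conjugate the $\ell$ values of $z$ with $0\leq\re z<\ell$.

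Near $b$ we have
\[\log|\gamma_a|=\ord_b(\gamma_a)\log|t|+c_a+O(|a|\,|t|),\]
where $c_a$ depends only on $a$. Since $\gamma_a(s_i)=1$ and $\ord_b\gamma_a\neq0$, there is a single real number $Y$ such that $\im z=Y+O(|a|e^{-\eta h})$ for all our values of $z$. Moreover $h\ll Y\ll dh\leq h^2$, by (H1) and (H3).

The isogeny $\phi_i$ is multiplication by some $\mu\in\CC$, and its integer matrix $(g_{kl})$ is given by
\[\mu\tau_1=g_{11}\tau_2+g_{12},\qquad\mu=g_{21}\tau_2+g_{22}.\]
This matrix has determinant $N$, so $g_{11}-g_{21}\tau_1=N/\mu$. Comparing areas gives $\mu=\rho\zeta$, with $\rho=(N\im\tau_2/\im\tau_1)^{1/2}$ and $|\zeta|=1$. Therefore
\[g_{21}=\frac{\rho\im\zeta}{\im\tau_2},\qquad g_{22}=\rho\re\zeta-g_{21}\re\tau_2,\qquad g_{11}=\frac{N}{\rho}\re\zeta+g_{21}\re\tau_1.\]
Put $\xi=\re z$. In these formulae, and in $\rho$, replace $\tau_k$ by $e_k(\xi+\sqrt{-1}\,Y)+\theta_k$. By \eqref{eq:poly}, this gives
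\[(g_{11},g_{21},g_{22})=\Psi(\xi,\zeta)+O(e^{-\eta h/2}).\]
Here the map $\Psi$ is the same for all clustered conjugates, and each of its coordinates is a linear combination of the monomials $\xi^k\zeta^l$ with $0\leq k\leq1$ and $|l|\leq1$. Also $|g_{11}|,|g_{21}|,|g_{22}|\leq h^{O(1)}$.

The polynomials of degree at most $8$ in three variables form a space of dimension $165$. Their composites with $\Psi$ lie in a space of dimension $9\cdot17=153$. So some such polynomial $F_0$, whose largest coefficient has absolute value $1$, satisfies $F_0\circ\Psi=0$. Then $|F_0(g_{11},g_{21},g_{22})|\leq e^{-\eta h/3}$ for all our matrices.

Consider the integer matrix whose rows list the $165$ monomials evaluated at these triples. If it had rank $165$, then Cramer's rule would bound every coefficient of $F_0$ by $h^{O(1)}e^{-\eta h/3}<1$. So its rank is smaller, and all the triples are zeros of a non-zero polynomial of degree at most $8$ with coprime integer coefficients. This polynomial has at most $8\ell^2$ zeros in $\F_\ell^3$. An element of $\mathcal{M}$ with $g_{21}\neq0$ is determined by its triple, and at most $2\ell^2$ elements of $\mathcal{M}$ have $g_{21}=0$. Hence $|\Omega|\leq10\ell^2$, and Lemma~\ref{lem:sheets} is proved.

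\subsection{Synthesis}

The set $\mathcal{M}/\{\pm1\}$ indexes the Puiseux branches of $X'$ over $b$. Let $b'\in X'$ lie over $b$, with ramification index $r(b')$. Then $r(b')$ branches pass through $b'$, and they are permuted transitively when $u$ is multiplied by the $\ell$-th roots of unity.

For each clustered $s_i$, the point $s_i'$ lies in the small disc around exactly one $b'$. Let $n(b')$ count the points so obtained. As we allowed every choice of $u$, all the branches through a point with $n(b')>0$ are represented in $\Omega$. By Lemmata~\ref{lem:cluster} and \ref{lem:sheets},
\[\sum_{b'}n(b')\geq\eta d\quad\text{and}\quad\sum_{n(b')>0}r(b')\leq10\ell^2.\]
A local coordinate at $b'$ is $t^{1/r(b')}$. So two distinct points $s_i',s_j'$ counted by $n(b')$ satisfy $\delta_w(s_i',s_j')\geq\eta h/r(b')-O(1)$, where $\delta_w$ now refers to $X'$. By the Cauchy--Schwarz inequality,
\[\sum_{i\neq j}\delta_w(s_i',s_j')\geq\eta h\sum_{b'}\frac{n(b')^2-n(b')}{r(b')}-O(d^2)\geq\eta h\left(\frac{\eta^2d^2}{10\ell^2}-d\right)-O(d^2).\]

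On the other hand, by (H1), the height of $s'$ with respect to a divisor of degree $1$ on $X'$ is $(1+o(1))h/\deg(X'/X)$. Since $d\to\infty$, Lemma~\ref{lem:mumford} and \eqref{eq:degree} give
\[\sum_{i\neq j}\delta_w(s_i',s_j')\leq\left(\frac{4[K:\Q]}{\ell^3-\ell}+o(1)\right)d^2h.\]
Dividing by $d^2h$ and passing to the limit, we obtain $\ell-\ell^{-1}\leq40[K:\Q]\eta^{-3}$. This contradicts \eqref{eq:ell}, and so Proposition~\ref{prop:height} is proved.

\section{Completing the proofs}\label{sec:count}

\subsection{Large Galois orbits}

Return to the three cases of Section~\ref{subsec:setup}. Let $s\in\U$ and $d=d(s)$. In case (a), let $N$ be the absolute value of the discriminant of $x_1(s)$. In the other cases, let $N$ be the least degree of an isogeny between $\E_{1,s}$ and $\E_{2,s}$. We claim that, for a constant $\kappa$ and a suitable $a\neq0$ with $\gamma_a(s)=0$,
\begin{equation}\label{eq:LGO}
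h(s)+N+|a|\ll d^\kappa.
\end{equation}
In case (a), Siegel's bound for class numbers gives $N\ll d^3$. Also $h(s)\ll N^{1/2}$, since $x_1(s)$ is an algebraic integer whose conjugates are $O(e^{\pi\sqrt N})$. In case (b), Lemma~\ref{lem:isog} gives $N\ll d^3$ and $h(s)\ll1+\log N$. In case (c), we use Proposition~\ref{prop:height} and Lemma~\ref{lem:isog}. In all cases, Lemma~\ref{lem:masser} then bounds $|a|$.

\subsection{Proof of Theorem~\ref{thm:mixed}}

Suppose that $\U$ is infinite. By \eqref{eq:LGO} and Northcott's theorem, $d$ is unbounded on $\U$.

For $p\in C(\CC)$, let $\tau_i(p)$ now denote the preimage of $x_i(p)$ under $j$ in the standard fundamental domain. Let $\Lambda$ be the kernel of $\exp_B\colon\CC\to B(\CC)$, and let $L_i(p)$ be the logarithm of $\gamma_i(p)$ in a fixed fundamental strip or parallelogram for $\Lambda$. Let $Z$ be the set of
\[(g,a,k;p)\in\mathrm{GL}_2^+(\R)\times\R^r\times(\Lambda\otimes\R)\times C(\CC)\]
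such that
\[\tau_1(p)=g\tau_2(p),\qquad\sum a_iL_i(p)=k,\]
and the differential $\sum a_i\,dL_i$ on $X$ is not identically zero. This set is definable in $\R_{\mathrm{an},\exp}$, see \cite{Pila11}.

Each conjugate of $s\in\U$ over $K$ is the last coordinate of a point of $Z$ for which the entries of $(g,a,k)$ are algebraic of degree at most $2$ and of height $\ll d^{10\kappa}$. Indeed, take $a$ as in \eqref{eq:LGO}; the condition on the differential holds by \eqref{eq:nonconst}, and $k\in\Lambda$ has coordinates $\ll|a|$. In cases (b) and (c), there is a rational $g$ of height $\ll N^{10}$ by \cite[Lemma~5.2]{HP12}. In case (a), we have $\tau_2=\sqrt{-1}$ and take $g=\left(\begin{smallmatrix}\im\tau_1&\re\tau_1\\0&1\end{smallmatrix}\right)$.

We apply the counting theorem of Habegger and Pila \cite[Cor.~7.2]{HP16}. It states that, for each $\epsilon>0$, there is $c$ such that the following holds. If more than $cT^\epsilon$ points $p$ occur in $Z$ with $(g,a,k)$ of degree at most $2$ and height at most $T$, then $Z$ contains a definable path along which $(g,a,k)$ is semialgebraic and $p$ is non-constant. Taking $\epsilon<1/(10\kappa)$ and $d$ large, we obtain such a path.

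After shrinking the path, we may assume that it is real analytic, and that the $\tau_i(p)$ and $L_i(p)$ are given along it by fixed holomorphic branches. The coordinates of $(g,a,k)$ generate a field $\mathcal{K}$ of functions on the path, of transcendence degree at most $1$ over $\CC$. The first equation defining $Z$ shows that $\tau_1,\ldots,\tau_e$ have transcendence degree at most $e-1$ over $\mathcal{K}$. Since $\sum a_i\,dL_i\neq0$, the second is a non-trivial linear equation over $\mathcal{K}$ for $L_{i_1},\ldots,L_{i_m}$. So these $e+m$ functions have transcendence degree at most $e+m-1$ over $\CC$ along the path. A polynomial relation between them along the path holds identically, because $p$ is non-constant. This contradicts Lemma~\ref{lem:monodromy}, and Theorem~\ref{thm:mixed} follows. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

Let $(x,P)\in C$ lie on a special subvariety $V\times W$ of codimension at least $2$. If $V$ and $W$ are both proper, then Theorem~\ref{thm:mixed} applies. Otherwise, one of them has codimension at least $2$. Since $C$ is generic, its projection to the corresponding factor is non-constant, and the closure of the image is a generic curve. Finiteness then follows from \cite[Th.~1.1]{BKS23} for the factor $G$, from \cite{Andre98} for $Y(1)^2$, and from \cite[Th.~1.1]{Papas26} for $Y(1)^3$. \qed

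\subsection{Proof of Corollary~\ref{cor:ML}}

For (1), let $c_1,\ldots,c_k$ be a maximal multiplicatively independent subset of $\Gamma$. Apply Theorem~\ref{thm:mixed} to the generic curve
\[\{(x,\,x-\alpha;\ x,\,x-\alpha,\,c_1,\ldots,c_k)\}\subset Y(1)^2\times\Gm^{k+2}.\]
For (2), let $P_1,\ldots,P_k$ be a maximal subset of $\Gamma$ which is independent over $\End(B)$. Apply Theorem~\ref{thm:mixed} to the generic curve of points $(f_1(P),f_2(P);P,P_1,\ldots,P_k)$ in $Y(1)^2\times B^{k+1}$. \qed

\end{document}
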